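\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\reals{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\one{{\mathbf 1}}
\def\eps{{\varepsilon}}

\begin{document}

\title{Sets with few distinct distances span\\ almost quadratically many rich lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a set of $n$ points in the plane with at most $n/K$ distinct distances.
We prove that, for every $\eps>0$ and every sufficiently large $K$, at least $n^{2-\eps}$ lines
contain $\Omega_\eps(K^2)$ points of $P$ each. In particular, a set with $O(n/\sqrt{\log n})$
distances spans $n^{2-\eps}$ lines with $\Omega(\log n)$ points each.
We also prove that in a set with at most $n^{2-\eps}$ collinear triples, all but an arbitrarily
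small fraction of the points have linearly many distinct distances to the others.
\end{abstract}

\section*{The problem and its background}

Write $D(P)$ for the number of distinct distances in a set $P$ of $n$ points in $\reals^2$.
The square grid has $D(P)=O(n/\sqrt{\log n})$, as Erd\H os observed~\cite{erd46}, and Guth and
Katz~\cite{GK} proved that $D(P)=\Omega(n/\log n)$ for every $P$. Erd\H os~\cite{erd86}
conjectured that any set which does as well as the grid has lattice structure. A grid has two
features that one can look for in such a set: none of its lines is very heavy, and a great many of
its lines are rich.

The first feature is known to persist. Sheffer, Zahl and de Zeeuw~\cite{SZZ} bounded the number of
points on a line or circle when $D(P)=o(n)$. Raz, Roche-Newton and Sharir~\cite{RRS} improved the
bound for lines to $n^{43/52}{\rm polylog}(n)$, assuming only that $D(P)\le n/5$.

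Much less is known about the second feature. If $D(P)\le n/K$, then Szemer\'edi's count of isosceles
triangles (see~\cite{erd75}) produces a line with $\Omega(K)$ points, and the crossing argument of
Sz\'ekely~\cite{Sz} raises this to $\Omega(K^2)$. The closest earlier result on the \emph{number} of
rich lines is due to Lund, Sheffer and de Zeeuw~\cite{LSZ}. They showed that if
$D(P)=O(n/\sqrt{\log n})$ and $0<\alpha\le1/4$, then either some line or circle contains $n^\alpha$
points of $P$, or there are $\Omega(n^{8/5-12\alpha/5-\eps})$ lines with $\Omega(\sqrt{\log n})$
points each. The grid itself satisfies the first alternative, and in that case the statement says
nothing about the number of rich lines.

\section*{Our results}

We obtain the optimal exponent for the number of rich lines, with no alternative case.

\begin{theorem}\label{main}
For every $\eps>0$ there are $c_0,K_0>0$ with the following property. If $P$ is a set of $n\ge2$
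points in the plane and $D(P)\le n/K$ for some $K\ge K_0$, then at least $n^{2-\eps}$ lines contain
at least $c_0K^2$ points of $P$ each.
\end{theorem}

Thus every set with $o(n)$ distances has $n^{2-o(1)}$ collinear triples, and every set with
$O(n/\sqrt{\log n})$ distances spans $n^{2-\eps}$ lines with $\Omega(\log n)$ points. The exponent $2$
cannot be increased, since $n$ points span fewer than $n^2$ lines.

Theorem~\ref{main} follows from a statement that only compares distances from a common point.
Let $\Gamma_K(P)$ be the set of ordered pairs $(x,y)$ of distinct points of $P$ such that the circle
through $y$ centered at $x$ contains at least $K$ points of $P$. Let $G_k(P)$ be the set of ordered
pairs of distinct points of $P$ whose line contains at least $k$ points of $P$.

\begin{theorem}\label{main2}
For all $\eps,\delta>0$ there is an $L$ such that, for every set $P$ of $n\ge 2$ points in the plane
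and every integer $k\ge3$,
$$
|\Gamma_{L\sqrt k}(P)|\ge\delta n^2\quad\Longrightarrow\quad |G_k(P)|\ge n^{2-\eps}.
$$
\end{theorem}

Szemer\'edi's argument gives linearly many distances when no three points are collinear. The case
$k=3$ shows that this hypothesis can be relaxed to any power saving in the number of collinear
triples.

\begin{cor}\label{triples}
For all $\eps,\delta>0$ there is a $c_1>0$ such that, if a set $P$ of $n\ge2$ points in the plane has
at most $n^{2-\eps}$ collinear triples, then all but at most $\delta n$ points of $P$ have at least
$c_1n$ distinct distances to the other points.
\end{cor}

The corollary fails for $\eps=0$ if one allows a logarithmic factor, as the grid shows. We do not
settle Erd\H os's further question of whether some line must contain $n^\eps$ points, and our proof
gives no explicit value of $L$.

The proof builds on the arithmetic method of OpenAI's weak pinned distance theorem~\cite{OAI}, which
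says that, for fixed $s>0$, the set $\Gamma_{n^s}(P)$ has size $o(n^2)$. From that paper we take the
choice of an extremal sequence, the passage to a number field, the estimate for small cells, the
variance identity (a relative of Gallagher's larger sieve~\cite{Gal}), and the division into bounded
and unbounded height. We prove all the versions that we need.

In~\cite{OAI} the variance identity is applied to the points on a circle, so the circles have to be
polynomially rich. Ours may contain only boundedly many points. The new ingredients are as follows.
First, having few pairs on rich lines is a property that the cells inherit. Second, if there are few
rich lines, then the perpendicular bisectors must repeat very often (an observation that underlies
\cite{LSZ}), so each of them is the axis of symmetry of a polynomially large subset of $P$. We apply
the variance identity to these subsets, and then reach a contradiction by composing reflections.

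\section*{Preliminary results}

We quote three results.

\begin{theorem}[{\bf Szemer\'edi and Trotter~\cite{ST}}]\label{ST}
For $t\ge2$, the number of lines that contain at least $t$ of $n$ given points is $O(n^2/t^3+n/t)$.
\end{theorem}

\begin{theorem}[{\bf Raz, Roche-Newton and Sharir~\cite{RRS}}]\label{heavy}
If $|P|=n$ and $D(P)\le n/5$, then every line contains $O(n^{43/52}{\rm polylog}(n))$ points of $P$.
\end{theorem}

\begin{theorem}[{\bf Sz\'ekely~\cite{Sz}}]\label{cross}
A multigraph with $n$ vertices, $e$ edges and maximum edge multiplicity $m$ either has $e=O(mn)$ or
has crossing number $\Omega(e^3/(mn^2))$.
\end{theorem}

\paragraph{Legs and fibers.}
Let $\Gamma$ be a set of ordered pairs of distinct points of a set $Y$. We call its elements $(x,y)$
\emph{legs}, and we call $x$ the \emph{pin} of the leg. The \emph{fiber} of $(x,y)$ is the set of all
$y'$ with $(x,y')\in\Gamma$ and $\|x-y'\|=\|x-y\|$. We order each fiber cyclically, clockwise around
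its pin. The next lemma is essentially Sz\'ekely's argument.

\begin{lemma}\label{szekely}
Let $|Y|=n$ and $|\Gamma|\ge\delta n^2$, and suppose that every fiber has at least $L\sqrt k$ points,
where $L$ is large in terms of $\delta$. Let $j\in\{1,2\}$. Then all but $O_\delta(L^{-2/3}n^2)$ legs
$(x,y)$ have the following property: there are at least $k$ pins $x'$ with $(x',y)\in\Gamma$ for
which the $j$th successor of $y$ is the same in the fibers of $(x,y)$ and of $(x',y)$.
\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality, some two distinct pins are joined by legs to $\Omega(\delta^2n)$
common points. Each pin has at most $n/(L\sqrt k)$ fibers, and two circles with distinct centers meet
at most twice. Hence $\delta^2n=O(n^2/(L^2k))$, that is, $k=O_\delta(n/L^2)$.

For each leg $(x,y)$ without the stated property, draw the circular arc about $x$ from $y$ to its
$j$th successor. This gives a multigraph with $e$ edges and multiplicity at most $2k$. The arcs lie on
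at most $n^2/(L\sqrt k)$ circles and have bounded overlap on each circle. After a small perturbation
they have $O(n^4/(L^2k)+n^2)$ crossings. By Theorem~\ref{cross}, either $e=O(kn)$ or
$e^3=O(n^6/L^2+kn^4)$.
\end{proof}

Note that all the pins $x'$ in the lemma lie on the perpendicular bisector of $y$ and its successor.

\paragraph{Heights.}
Suppose that the points of $Y$ have algebraic coordinates. For $p=(p_1,p_2)$ put $z_p=p_1+ip_2$ and
$w_p=p_1-ip_2$, so that
$$
\|p-p'\|^2=(z_p-z_{p'})(w_p-w_{p'}).
$$
Let $\F$ be a Galois number field that contains all the $z_p$ and $w_p$. By a \emph{place} $v$ we mean
either an embedding of $\F$ in $\C$ (an \emph{infinite} place), with weight $d_v=1/[\F:\Q]$, or a
finite place above a prime $\mathfrak p$ of $\Q$, with weight $d_v=[\F_v:\Q_{\mathfrak p}]/[\F:\Q]$.
The absolute value $|\cdot|_v$ extends the usual one on $\Q$ at that place. The infinite places have
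total weight $1$, and the product formula states that $\sum_vd_v\log|a|_v=0$ for $a\ne0$.

The height of $a\in\F$ is $h(a)=\sum_vd_v\log^+|a|_v$. It is invariant under Galois conjugation and
satisfies $h(ab)\le h(a)+h(b)$ and $h(a\pm b)\le h(a)+h(b)+\log2$. For $a\ne0$ we have
$h(a)=h(1/a)=\frac12\sum_vd_v\bigl|\log|a|_v\bigr|$. See~\cite[Chapter 1]{BG}. We write
$h_p=h(z_p)=h(w_p)$.

\paragraph{Cells.}
A \emph{cell} is a closed ball, of some radius $\rho>0$, at some place $v$. At a finite place the
balls of radius $\rho$ partition $\F_v$, and we give them the counting measure. At an infinite place
we take all discs of radius $\rho$ in $\C$, and measure them by the area of the set of their centers
divided by $\pi\rho^2$. In both cases, the cells of radius $\rho$ that contain a given point have
measure $1$. The symbol $\int$, with no variable shown, denotes integration over the cells of radius
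$\rho$ at $v$, then against $d\rho/\rho$, and finally summation over $v$ with the weights $d_v$.

We identify a cell $B$ with the set $\{p\in Y\mid z_p\in B\}$. Using $w$ in place of $z$ gives the
\emph{$w$-cells}, and all that we prove for cells also holds for $w$-cells, by symmetry.

The cells of radius $\rho$ that contain two given points at distance $u\rho$ have a measure
$\kappa_v(u)$ that depends only on $u$. At a finite place $\kappa_v(u)=\one[u\le1]$. At an infinite
place $\kappa_v$ is nonincreasing, vanishes for $u\ge2$, and satisfies $1-\kappa_v(u)=O(u)$.

\begin{lemma}\label{cells}
Let $p,p',r,r'\in Y$, with $p\ne p'$.
\begin{enumerate}
\item[(a)] If $r\ne r'$, then $\int\bigl(\one[p,p'\in B]-\one[r,r'\in B]\bigr)=0$, and the integral
converges absolutely.
\item[(b)] $\int\one[p,p'\in B,\ r\notin B]=O(1+h_p+h_{p'}+h_r)$.
\item[(c)] If $a\in\F$ is nonzero, then the integral of $\one[p,p'\in B]$ over the cells of radius at
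most $|a|_v$ equals $h\bigl((z_p-z_{p'})/a\bigr)+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The contribution of a place $v$ to (a) is $\log|z_r-z_{r'}|_v-\log|z_p-z_{p'}|_v$, by scale
invariance. Its contribution to (b) is at most $\log^+(|z_r-z_p|_v/|z_{p'}-z_p|_v)$, and its
contribution to (c) is $\log^+(|a|_v/|z_p-z_{p'}|_v)$. The last two statements are exact at the finite
places, and hold up to an additive $O(1)$ at the infinite ones. Now sum over $v$, using the product
formula for (a). The integrand in (a) vanishes at all but finitely many places and for all small
$\rho$. For large $\rho$ it is supported on cells of measure $O(1/\rho)$, so the convergence is
absolute.
\end{proof}

For a probability distribution $q$ on ordered pairs of distinct points, write $q[B]$ for the
probability that both points lie in $B$. By part (a), any two such distributions satisfy
\begin{equation}\label{product}
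\int\bigl(q[B]-q'[B]\bigr)=0 .
\end{equation}

\section*{Proof of Theorem \ref{main}}

We assume Theorem~\ref{main2} for now. Put $\eta=\min\{\eps/6,1/10\}$, and let $L$ be the constant
that Theorem~\ref{main2} gives for $\eta$ and $\delta=1/3$. Since $n\ge K\ge K_0$, we may assume that
$n$ is large.

Around each point of $P$ there are at most $n/K$ circles that meet $P$. Those with fewer than $K/2$
points account for at most $n/2$ points, so $|\Gamma_{K/2}(P)|\ge n^2/3$. Put
$k=\lfloor(K/2L)^2\rfloor$, which is at least $3$ if $K_0$ is large. Theorem~\ref{main2} gives
$|G_k(P)|\ge n^{2-\eta}$.

Let $M$ be the largest number of collinear points of $P$, and put $t=n^{2\eta}$. Summing
Theorem~\ref{ST} over dyadic ranges, the number of pairs on lines with at least $t$ points is
$O(n^2/t+nM)$. By Theorem~\ref{heavy}, this is $o(n^{2-\eta})$. Hence at least half of the pairs in
$G_k(P)$ lie on lines with fewer than $t$ points. There are therefore at least
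$n^{2-\eta}/(2t^2)\ge n^{2-\eps}$ lines with at least $k=\Omega(K^2)$ points each. \qed

\paragraph{Proof of Corollary \ref{triples}.}
We may assume that $n$ is large, so that $|G_3(P)|\le6n^{2-\eps}<n^{2-\eps/2}$. By
Theorem~\ref{main2}, $|\Gamma_{L\sqrt3}(P)|<\delta n^2/3$ for some $L=L(\eps,\delta)$. Thus all but
$\delta n$ points $x$ are the pins of fewer than $n/3$ of these pairs. For such an $x$, at least $n/2$
points lie on circles about $x$ with fewer than $L\sqrt3$ points, so $x$ has at least $n/(2\sqrt3L)$
distinct distances. \qed

\section*{Proof of Theorem \ref{main2}}

Suppose that the theorem fails for some $\eps$ and $\delta$. We construct a sequence of
counterexamples with additional regularity. All asymptotic notation refers to this sequence, and the
implied constants may depend on the fixed numbers $s,c,\theta$ defined next.

\paragraph{An extremal sequence.}
For $s>0$ and $L\ge1$, let $F(s,L)$ be the supremum of
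$$
\frac{|\Gamma_{L\sqrt k}(Y)|}{|Y|(|Y|-1)}
$$
over all integers $k\ge3$ and all finite planar sets $Y$, with at least two points, that satisfy
$|G_k(Y)|\le|Y|^{2-s}$. This function is nonincreasing in both arguments. Put
$\Theta(s)=\lim_{L\to\infty}F(s,L)$.

By assumption, $\Theta(\eps)\ge\delta$. For $s>2$ the condition on $Y$ says that no line contains $k$
of its points, so $\Theta(s)=0$ by Lemma~\ref{szekely}. Hence $s_*=\sup\{s\mid\Theta(s)>0\}$ lies in
$[\eps,2]$. Put $c=s_*/5$, and fix a continuity point $s$ of $\Theta$ with $(1-c)s_*<s<s_*$. Then
$s>3c$ and $\theta:=\Theta(s)>0$. As $L\to\infty$ we have
\begin{equation}\label{extremal}
F(s+o(1),L)\le\theta+o(1)\quad\text{and}\quad F\left(\frac{s}{1-c}+o(1),L\right)=o(1).
\end{equation}

\begin{lemma}\label{sequence}
There is a sequence of sets $Y$ with algebraic coordinates, integers $k\ge3$, and sets $\Gamma$ of legs
in $Y$, with $n=|Y|\to\infty$ and a parameter $L\to\infty$, such that
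\begin{enumerate}
\item[(i)] $|\Gamma|=(\theta+o(1))n^2$, and every fiber has at least $L\sqrt k$ points;
\item[(ii)] every point belongs to at least $(1-o(1))\,2|\Gamma|/n$ legs;
\item[(iii)] every point belongs to $O(n^{1-s}\log n)$ pairs of $G:=G_k(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each large $L$, choose $k$ and a set $Y_0$ of $N$ points with $|G_k(Y_0)|\le N^{2-s}$ and
$|\Gamma_{L^2\sqrt k}(Y_0)|\ge(\theta-o(1))N^2$. The pattern of collinear triples and of equal
distances in $Y_0$ is described by polynomial equations and inequalities over $\Q$. The real algebraic
numbers form a real closed field, so we may assume that $Y_0$ has algebraic coordinates.

Start with the legs $\Gamma_{L^2\sqrt k}(Y_0)$. Delete the points that are the first entry of more than
$N^{1-s}\log N$ pairs of $G_k(Y_0)$. There are at most $N/\log N$ of them, so this costs $o(N^2)$
legs. Let $\eta\to0$ slowly, and repeat the following two operations, giving priority to the first.
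If a fiber has fewer than $L\sqrt k$ points, delete its legs. If $m$ points remain, and one of them
belongs to fewer than $2(\theta-\eta)(m-1)$ legs, delete that point.

There were at most $N^2/(L^2\sqrt k)$ fibers initially, so the first operation costs at most $N^2/L$
legs in total. Suppose that the number of points drops to $m=\lceil N/2\rceil$. The second operation
has then cost at most $(\theta-\eta)(N(N-1)-m(m-1))$ legs. After the small fibers are removed, at least
$(\theta/4+3\eta/4-o(1))N^2$ legs remain, where the $o(1)$ does not depend on $\eta$. But the remaining
set has at most $N^{2-s}=m^{2-s+o(1)}$ pairs on lines with $k$ or more points, so by
\eqref{extremal} it has at most $(\theta/4+o(1))N^2$ legs. This is a contradiction if $\eta\to0$
slowly enough.

The process therefore stops with $n\ge N/2$ points, each in at least $2(\theta-\eta)(n-1)$ legs.
Another use of \eqref{extremal} gives $|\Gamma|\le(\theta+o(1))n^2$, and (i)--(iii) follow.
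\end{proof}

Let $\mu$, $\pi$ and $q$ be the uniform distributions on $Y$, on the ordered pairs of distinct points
of $Y$, and on $\Gamma$, respectively. By (i), $q=O(\pi)$ pointwise. Define
\begin{equation}\label{defH}
H=1+\min_{p_0\ne p_1}\ \E_{p\sim\mu}\,h\left(\frac{z_p-z_{p_0}}{z_{p_1}-z_{p_0}}\right),
\end{equation}
where $p_0,p_1$ range over $Y$. After applying a similarity, we may assume that $\E_\mu h_p=H-1$.

Call a cell \emph{fine} if it contains at most $n^{1-c}$ points of $Y$, and \emph{coarse} otherwise.
The following lemma is proved in the appendix.

\begin{lemma}\label{fine}
$\int_{\rm fine}\pi[B]=o(H)$.
\end{lemma}

\paragraph{Large subsets are equidistributed.}
For $y\in Y$ put
$$
U(y)=\int_{\rm fine}\one[y\in B]\,\frac{|B|-1}{n-1}.
$$
By Lemma~\ref{fine}, $\E_\mu U=o(H)$. Choose $\eta_n\to0$ slowly, and call $y$ \emph{regular} if
$h_y\le H\log n$ and $U(y)\le\eta_nH$, both for cells and for $w$-cells. By Markov's inequality, all but
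$o(n)$ points are regular.

Let $\Lambda$ be a set of $N\ge n^{2c}$ regular points. Let $\lambda$ be the uniform distribution on
the ordered pairs of distinct points of $\Lambda$, and let $\chi$ be the uniform distribution on the
pairs $(y,p)$ with $y\in\Lambda$ and $p\in Y\setminus\{y\}$. For a cell $B$, write
$l=|B\cap\Lambda|/N$ and $m=\mu(B)$. Then
\begin{equation}\label{laws}
\lambda[B]=l^2-\frac{l(1-l)}{N-1},\qquad
\chi[B]=lm-\frac{l(1-m)}{n-1},\qquad
\pi[B]=m^2-\frac{m(1-m)}{n-1}.
\end{equation}

\begin{lemma}\label{equi}
Uniformly over all such sets $\Lambda$, the three correction terms in \eqref{laws} have integral
$o(H)$ over the coarse cells, and
$$
\Delta(\Lambda):=\int_{\rm coarse}(l-m)^2+\int_{\rm fine}\bigl(\lambda[B]+\chi[B]\bigr)=o(H).
$$
\end{lemma}

\begin{proof}
On a coarse cell we have $m>n^{-c}$, $\chi[B]\ge lm/2$ and $\pi[B]\ge m^2/2$. Since
$l(1-l)\le l(1-m)+m(1-l)$, each correction term is
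$$
O(n^c/N)\cdot\bigl(\chi[B](1-m)+\pi[B](1-l)+\pi[B](1-m)\bigr).
$$
By Lemma~\ref{cells}(b), the second factor has integral $O(H\log n)$. This proves the first claim.

By \eqref{product}, $\int(\lambda[B]-2\chi[B]+\pi[B])=0$. On the coarse cells the integrand is
$(l-m)^2$, up to the correction terms. Therefore
$$
\int_{\rm coarse}(l-m)^2+\int_{\rm fine}\lambda[B]\le2\int_{\rm fine}\chi[B]+o(H).
$$
Finally, $\int_{\rm fine}\chi[B]$ is the average of $U$ over $\Lambda$, which is at most $\eta_nH$.
\end{proof}

\paragraph{Balanced lines.}
For distinct $p,p'\in Y$ put $\tau(p,p')=(z_p-z_{p'})/(w_p-w_{p'})$. This number depends only on the
line $\ell$ through $p$ and $p'$, and we also denote it by $\tau_\ell$. The reflection $\sigma$ in
$\ell$ is given by
\begin{equation}\label{reflect}
z_{\sigma r}-z_p=\tau_\ell\,(w_r-w_p).
\end{equation}
Call a line \emph{balanced} if it contains at least $k$ points of $Y$, and there is a set $\Lambda$ of
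at least $n^{2c}$ regular points whose mirror image $\sigma\Lambda$ also consists of regular points of
$Y$. We fix one such $\Lambda$ for each balanced line.

\begin{lemma}\label{slope}
There are real numbers $c_v$, depending only on $Y$, such that
$$
\sum_vd_v\bigl|\log|\tau_\ell|_v-c_v\bigr|=o(H),
$$
uniformly over all balanced lines $\ell$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be any set as in Lemma~\ref{equi}. Let $f_\Lambda(v,\rho)\in[0,1]$ be the integral of
$\lambda[B]$ over the cells of radius $\rho$ at $v$, and define $f_Y$ in the same way using $\pi[B]$.
In this proof, integrals of functions of $(v,\rho)$ are taken against $d_v\,d\rho/\rho$.

At a fixed $(v,\rho)$, the integral of $(l+m)^2$ over the cells is at most $4$. By the Cauchy-Schwarz
inequality, the square of the integral of $l^2-m^2$ over the coarse cells is thus at most four times
the integral of $(l-m)^2$ over them. The rest of $f_\Lambda-f_Y$ comes from the fine cells and from
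the correction terms. It is bounded, and its absolute value has integral $o(H)$, by
Lemmas~\ref{fine} and~\ref{equi}. Hence
$$
\int(f_\Lambda-f_Y)^2=o(H).
$$
Next, $f_Y(1-f_Y)$ is the expectation of
$\kappa_v(|z_p-z_{p'}|_v/\rho)\,(1-\kappa_v(|z_r-z_{r'}|_v/\rho))$ for two independent pairs drawn from
$\pi$. Therefore
$$
\int f_Y(1-f_Y)=O\left(1+\E\,h\left(\frac{z_r-z_{r'}}{z_p-z_{p'}}\right)\right)=O(H).
$$
Put $\varphi(t)=3t^2-2t^3$, so that $|\varphi(a)-\varphi(b)|\le6b(1-b)|a-b|+3|a-b|^2$ on $[0,1]$. The
last two displays and the Cauchy-Schwarz inequality give
$\int|\varphi(f_\Lambda)-\varphi(f_Y)|=o(H)$.

Define a logarithmic radius of $\Lambda$ at $v$ by
$$
R_v(\Lambda)=\int_0^\infty\bigl(\one[\rho>1]-\varphi(f_\Lambda(v,\rho))\bigr)\frac{d\rho}{\rho}.
$$
Define $R_v(Y)$ similarly, and define $R'_v$ by using $w$-cells. We have shown that
$\sum_vd_v|R_v(\Lambda)-R_v(Y)|=o(H)$, and the same holds for $R'_v$.

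Now let $\Lambda$ be the set attached to a balanced line $\ell$. By \eqref{reflect}, the differences of
$z$ on $\sigma\Lambda$ are $\tau_\ell$ times the differences of $w$ on $\Lambda$, so
$R_v(\sigma\Lambda)=R'_v(\Lambda)+\log|\tau_\ell|_v$. The lemma follows, with $c_v=R_v(Y)-R'_v(Y)$.
\end{proof}

\paragraph{Most bisectors are balanced.}
Given a leg $(x,y)$, put $y_1=y$, and let $y_2,y_3$ be the next two points of its fiber. Let
$\ell_{ij}$ be the perpendicular bisector of $y_i$ and $y_j$. All three bisectors pass through $x$.
Call the leg \emph{typical} if $y$ is regular and $\ell_{12}$, $\ell_{13}$, $\ell_{23}$ are all
balanced.

We claim that all but $o(n^2)$ legs are typical. The maps $(x,y)\mapsto(x,y_j)$ permute $\Gamma$.
Hence, for all but $o(n^2)$ legs, the points $y_1,y_2,y_3$ are regular and, by Lemma~\ref{szekely},
each $\ell_{ij}$ contains at least $k$ points of $Y$. The number of pairs $(x,\ell)$, where $\ell$
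contains at least $k$ points of $Y$ and $x$ is one of them, is at most $|G|=O(n^{2-s}\log n)$. If
$\ell$ is not balanced, then fewer than $n^{2c}$ of the legs under consideration have pin $x$ and
$\ell_{ij}=\ell$, because $y_i$ and $x$ determine the leg. Since $s>3c$, the claim follows.

For a typical leg write $\tau_{ij}=\tau_{\ell_{ij}}$. By \eqref{reflect},
\begin{equation}\label{tauij}
\tau_{ij}=\frac{z_{y_j}-z_x}{w_{y_i}-w_x}=\frac{z_{y_i}-z_x}{w_{y_j}-w_x},
\qquad\text{and so}\qquad \tau(x,y)=\frac{\tau_{12}\,\tau_{13}}{\tau_{23}}.
\end{equation}
Lemma~\ref{slope} therefore shows that, uniformly over all typical legs,
\begin{equation}\label{legslope}
\sum_vd_v\bigl|\log|\tau(x,y)|_v-c_v\bigr|=o(H).
\end{equation}

After passing to a subsequence, either $H\to\infty$ or $H=O(1)$. We rule out both cases.

\paragraph{The case of unbounded height.}
Suppose that $H\to\infty$. For each ordered pair $(y,y_2)$ that arises from at least two pins, fix a
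permutation $x\mapsto x'$ of those pins with no fixed points. By Lemma~\ref{szekely}, the map
$(x,y)\mapsto(x',y)$ is defined on all but $o(n^2)$ legs, and it is injective. So there are
$\Omega(n^2)$ legs for which both $(x,y)$ and $(x',y)$ are typical.

For each such leg, the line through $x$ and $x'$ is the balanced line $\ell_{12}$. In particular,
$(x,x')\in G$, and $y$ does not lie on this line. Since $|G|=O(n^{2-s}\log n)$, a single pair $(x,x')$
occurs for a set $\Lambda$ of $N\ge n^{2c}$ points $y$, all of them regular.

Fix this pair, and put $Z_p=(z_p-z_x)/(z_{x'}-z_x)$ and $W_p=(w_p-w_x)/(w_{x'}-w_x)$. For
$y\in\Lambda$, consider
$$
t=\frac{\tau(x,y)}{\tau(x,x')}=\frac{Z_y}{W_y}
\qquad\text{and}\qquad
t'=\frac{\tau(x',y)}{\tau(x,x')}=\frac{Z_y-1}{W_y-1}.
$$
By \eqref{legslope} and Lemma~\ref{slope}, both numbers have height $o(H)$. They are distinct, because
$x,x',y$ are not collinear, and solving for $Z_y$ gives $Z_y=t(1-t')/(t-t')$. Hence
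\begin{equation}\label{small}
h(Z_y)=o(H)\quad\text{uniformly for } y\in\Lambda.
\end{equation}

We now transfer this bound from $\Lambda$ to all of $Y$. Let $\int'$ denote the integral over the cells
of radius at most $|z_{x'}-z_x|_v$. By Lemma~\ref{cells}(c) and \eqref{small},
$\int'\lambda[B]=o(H)$. On a coarse cell we have $l/N\le n^{-c}lm$, and so
$$
lm\le2l^2+(l-m)^2\le2\lambda[B]+2n^{-c}lm+(l-m)^2.
$$
Thus $\chi[B]\le lm=O(\lambda[B]+(l-m)^2)$ on coarse cells. With Lemma~\ref{equi}, this gives
$\int'\chi[B]=o(H)$. Using Lemma~\ref{cells}(c) again, we obtain
$$
\E_{(y,p)\sim\chi}\,h(Z_p-Z_y)=o(H).
$$
The distribution of $p$ under $\chi$ is at least $\mu/2$, so \eqref{small} yields
$\E_\mu h(Z_p)=o(H)$. But $\E_\mu h(Z_p)\ge H-1$ by \eqref{defH}, a contradiction.

\paragraph{The case of bounded height.}
Suppose that $H=O(1)$. Draw a typical leg uniformly at random. Each pair $(x,y_j)$ then has
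distribution $O(\pi)$. By \eqref{tauij},
$$
\omega:=\frac{\tau_{12}}{\tau_{13}}=\frac{z_{y_2}-z_x}{z_{y_3}-z_x}\ne1,
$$
and $\E\,h(\omega-1)=O(1)$. Independently, draw an infinite place $v$ according to the weights $d_v$.
Then $\E\log^+(1/|\omega-1|_v)=O(1)$, so there is a constant $\eta>0$ such that $|\omega-1|_v\ge\eta$
with probability at least $1/2$.

We need two further quantities. The first is
$$
M_v=\E_{(p,p')\sim\pi}\left(\log^+|z_p|_v+\log^+|w_p|_v+\log^+\frac1{|z_p-z_{p'}|_v}
+\log^+\frac1{|w_p-w_{p'}|_v}\right),
$$
which satisfies $\sum_vd_vM_v=O(1)$. For the second, let $\Lambda_j$ be the set attached to
$\ell_{1j}$, and let $\sigma_j$ be the reflection in that line, for $j=2,3$. Let $\Delta_v$ be the
total contribution of the place $v$ to $\Delta(\Lambda_j)$ for $w$-cells and to
$\Delta(\sigma_j\Lambda_j)$ for cells. By Lemma~\ref{equi}, $\sum_vd_v\Delta_v=o(1)$ for every typical
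leg.

By Markov's inequality, we can fix an infinite place $v$, for each member of the sequence, such that
$M_v=O(1)$, $\E\Delta_v=o(1)$, and $|\omega-1|_v\ge\eta$ for at least a quarter of the typical legs.
From now on we regard all numbers as complex numbers by means of $v$. (The numbers $z_p$ and $w_p$ need
no longer be complex conjugates.) Since $M_v=O(1)$, the distributions of $z_p$ and of $w_p$, for
$p\sim\mu$, converge weakly along a subsequence to probability measures $\nu$ and $\nu'$ on $\C$, and
neither measure has atoms.

Consider the group of maps $\zeta\mapsto a\zeta+b$, with $a\ne0$, that preserve $\nu$. It contains no
nontrivial translation, because $\nu$ is a probability measure. Its commutators are translations, so
it is abelian. Hence there is a point $\zeta_0$ that is the unique fixed point of each of its
nonidentity elements.

Each of the following events has probability at least $0.99$, if the constants are chosen suitably:
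\begin{itemize}
\item the numbers $z_x$, $w_x$, $\tau_{12}^{\pm1}$ and $\tau_{13}^{\pm1}$ are bounded by a constant
(by \eqref{tauij} and $M_v=O(1)$);
\item $|z_x-\zeta_0|$ is at least a positive constant (as $\nu$ has no atoms);
\item $\Delta_v=o(1)$.
\end{itemize}
For each member of the sequence, choose a leg for which these events occur and $|\omega-1|\ge\eta$.
Along a further subsequence, $z_x$ and $w_x$ converge to limits $\zeta\ne\zeta_0$ and $\zeta'$, and the
maps
$$
u\mapsto z_x+\tau_{1j}(u-w_x),\qquad j=2,3,
$$
converge to invertible affine maps $A_2$ and $A_3$. Both send $\zeta'$ to $\zeta$, and their linear
coefficients are different.

We claim that $A_2$ and $A_3$ both carry $\nu'$ to $\nu$. On a fine cell,
$(l-m)^2\le\lambda[B]+l/N+n^{-c}m$. So $\Delta_v=o(1)$ implies that, for each of our four sets, the
integral of $(l-m)^2$ over the discs at $v$ with radii in any fixed interval $[\rho,2\rho]$ tends to
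$0$. A continuous function with compact support is uniformly approximated by its averages over small
discs. By the Cauchy-Schwarz inequality, the distribution of $w$ on $\Lambda_j$ therefore converges to
$\nu'$, and the distribution of $z$ on $\sigma_j\Lambda_j$ converges to $\nu$. The claim now follows
from \eqref{reflect}.

Thus $A_2A_3^{-1}$ preserves $\nu$, is not the identity, and fixes the point $\zeta\ne\zeta_0$. This
contradiction completes the proof of Theorem~\ref{main2}. \qed

\appendix

\section*{Appendix: The fine cells}

Here we prove Lemma~\ref{fine}. The argument adapts Section~4 of~\cite{OAI}, with discs in place of
random grids. The main change is that our extremal inequality applies only to subsets with few pairs
on rich lines, so we must show that almost all cells have this property.

\subsection*{Consequences of extremality}

Put $\vartheta=L^{-1/2}$. For $B\subseteq Y$, write $q[B]=I(B)+J(B)$. Here $I(B)$ counts the legs in
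$B\times B$ for which at least a fraction $\vartheta$ of the fiber lies in $B$, and $J(B)$ counts the
other legs in $B\times B$. Summing over the fibers shows that $J(B)\le\vartheta$.

Call $B$ \emph{sparse} if $|G\cap(B\times B)|\le|B|^2n^{-s}\log^2n$. A sparse set satisfies
$|G_k(B)|\le|B|^{2-s+o(1)}$. If also $|B|\le n^{1-c}$, then $|G_k(B)|\le|B|^{2-s/(1-c)+o(1)}$. The legs
counted by $I(B)$ belong to $\Gamma_{\sqrt L\sqrt k}(B)$. Hence \eqref{extremal} and
Lemma~\ref{sequence}(i) give, uniformly over all sparse sets,
\begin{equation}\label{subset}
I(B)\le(1+o(1))\,\pi[B],\qquad\text{and}\qquad I(B)=o(1)\,\pi[B]\ \text{ if } |B|\le n^{1-c}.
\end{equation}

\begin{lemma}\label{large}
Uniformly over $B\subseteq Y$, we have $q[B]-\pi[B]\le o(1)(1-\mu(B))$.
\end{lemma}

\begin{proof}
Let $A=Y\setminus B$, and fix $\beta>0$. If $\mu(A)\le\beta$, then $q[A]=O(\beta\mu(A))$. Otherwise $A$
is sparse, by Lemma~\ref{sequence}(iii), and so $q[A]\le\pi[A]+o(1)$. Letting $\beta\to0$ slowly, we
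get $q[A]-\pi[A]\le o(1)\mu(A)$ in all cases. If $q_1$ and $q_2$ are the marginals of $q$, then
$$
q[B]-\pi[B]=q[A]-\pi[A]+2\mu(A)-q_1(A)-q_2(A),
$$
and Lemma~\ref{sequence}(ii) completes the proof.
\end{proof}

For the rest of the appendix, fix $\beta\in(0,1/2)$, and call a cell \emph{small} if $\mu(B)<\beta$.
The constants in the $O(\cdot)$ notation do not depend on $\beta$. A random point lies outside a small
cell with probability at least $1/2$, so Lemma~\ref{cells}(b) gives
\begin{equation}\label{design}
\int_{\rm small}\one[p,p'\in B]=O(H+h_p+h_{p'})\qquad\text{for } p\ne p'.
\end{equation}

\begin{lemma}\label{inherit}
The integral of $q[B]$ over the small cells that are not sparse is $o(H)$.
\end{lemma}

\begin{proof}
Such a cell satisfies $q[B]=O(|B|^2/n^2)=O(n^{s-2}\log^{-2}n)\cdot|G\cap(B\times B)|$. By
\eqref{design} and Lemma~\ref{sequence}(iii),
$$
\int_{\rm small}|G\cap(B\times B)|=O\Bigl(\sum_{(p,p')\in G}(H+h_p+h_{p'})\Bigr)=O(n^{2-s}H\log n).
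$$
So the integral in question is $O(H/\log n)$.
\end{proof}

\subsection*{Cells that miss most of a fiber}

\begin{lemma}\label{miss}
$\int_{\rm small}J(B)=O\bigl((\vartheta+\beta)H\bigr)$.
\end{lemma}

\begin{proof}
To sample $q$, choose a fiber with probability proportional to its size, and then choose a point of it.
Fix a fiber, with pin $x$ and uniform distribution $f$, and fix a place $v$. We must bound the integral
of $f(B)$ over the small cells $B\ni x$ at $v$ with $f(B)<\vartheta$.

Put $S(\rho)=\{p\in Y\mid |z_p-z_x|_v\le\rho\}$. Call $\rho$ \emph{thin} if $f(S(\rho))<\vartheta$ and
$\mu(S(\rho))<\beta$. The thin radii form an interval $(0,\rho_0)$. At a finite place, the integral
that we must bound equals
\begin{equation}\label{thin}
\int_0^{\rho_0}f(S(\rho))\,\frac{d\rho}{\rho}.
\end{equation}
At an infinite place, a cell of radius $\rho<\rho_0/2$ that contains $x$ lies in $S(2\rho)$, so these
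cells contribute at most \eqref{thin}. A larger cell can contribute only if it contains $x$ but not
all of $S(2\rho_0)$. Such cells of radius $\rho$ have measure $O(\rho_0/\rho)$, so they contribute
$O(\vartheta)$ in total. It remains to bound the average of \eqref{thin}.

The product $r=|z_y-z_x|_v|w_y-w_x|_v$ is constant on the fiber. Put $\rho'=r/\rho$ and
$S'=\{p\in Y\mid|w_p-w_x|_v<\rho'\}$. A point of the fiber lies in $S(\rho)$ if and only if it lies
outside $S'$. We split the thin radii into two classes.

Suppose first that $\mu(S')\le1/2$. Since $f(S')>1-\vartheta\ge1/2$, we have
$f(S(\rho))\le4\vartheta f(S')(1-\mu(S'))$. The integral of the right-hand side over all radii is
$$
4\vartheta\ \E_{y\sim f,\,p\sim\mu}\log^+\frac{|w_p-w_x|_v}{|w_y-w_x|_v}.
$$
Summing over $v$, averaging over the fibers and using $q=O(\pi)$, we get $O(\vartheta H)$.

Suppose next that $\mu(S')>1/2$. Fix $y$ in the fiber. We bound the logarithmic length of the set of
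radii in this class for which $y\in S(\rho)$, that is, $|w_y-w_x|_v\ge\rho'$. For each such radius, a
pair $(p,p')\sim\pi$ lies in $S'$ with probability at least $1/5$, and then
$$
|w_p-w_{p'}|_v<\rho'\le|w_y-w_p|_v
$$
if $v$ is finite. If $v$ is infinite, the same holds with $|w_p-w_{p'}|_v/2$ on the left, provided that
$|w_y-w_x|_v\ge2\rho'$. This proviso excludes a range of logarithmic length $\log2$. The length in
question is therefore $O(b_v(y))$, where
$$
b_v(y)=\one[v\text{ is infinite}]+\E_{(p,p')\sim\pi}\log^+\frac{|w_y-w_p|_v}{|w_p-w_{p'}|_v}.
$$
Note that $b_v(y)$ does not depend on $x$, and that $\E_\mu\sum_vd_vb_v(y)=O(H)$.

Moreover, this set of radii is empty unless $\mu(S(|z_y-z_x|_v))<\beta$. For fixed $y$ and $v$, the
points $x$ with this property have $\mu$-measure at most $6\beta$. At a finite place, take such an $x$
with $z_x$ farthest from $z_y$. Its ball $S(|z_y-z_x|_v)$ contains all the others. At an infinite place
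the same argument works within each of six sectors of angle $60^\circ$ with apex $z_y$, as
in~\cite{Sto}. Since $q=O(\pi)$, the second class contributes $O(\beta H)$.
\end{proof}

\subsection*{Proof of Lemma \ref{fine}}

By \eqref{product}, $\int(q[B]-\pi[B])=0$. A cell that is not small has $\pi[B]\ge\beta^2/2$. By
Lemmas~\ref{large} and~\ref{cells}(b), the contribution of these cells is at most
$$
o(1)\,\beta^{-2}\int\pi[B](1-\mu(B))=o(H).
$$
For the small cells we use \eqref{subset} and Lemmas~\ref{inherit} and~\ref{miss}. We also use the
bound $\int_{\rm small}\pi[B]=O(H)$, which follows from \eqref{design}. All fine cells are small once
$n$ is large, so
$$
\int_{\rm small}\bigl(q[B]-\pi[B]\bigr)\le-\int_{\rm fine}\pi[B]+O(\beta H)+o(H).
$$
Together these give $\int_{\rm fine}\pi[B]\le O(\beta H)+o(H)$. Since $\beta$ is arbitrary, the lemma
follows. \qed

\end{document}
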